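# The limiting distribution of the poles of Painlevé transcendents with arbitrary monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large-parameter limit theorem for the tau functions of 2×2 isomonodromic systems with any number of poles of any order. It covers all six Painlevé equations and the Garnier systems. The monodromy data need not be generic or irreducible, and may vary exponentially with the large parameter $N$. We show that $N^{-2}\log|\tau_N|$ converges, up to additive constants, on the whole deformation space. The limit is determined by an equivariant map to a real tree built from the monodromy. For the Painlevé equations we obtain the density of the zeros of $\tau_N$ and their local lattice structure. For generic solutions of Painlevé VI the density is universal and is given by Strebel differentials.

## 1. Introduction

When the parameters of a Painlevé equation are large, the poles of its solutions appear to fill regions of the plane with slowly varying lattices. This has been proved one family at a time.

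- Rational solutions of $P_{II}$ were treated by Buckingham and Miller [7] and by Bertola and Bothner [4]. Kapaev [15] studied scaling limits of general $P_{II}$ transcendents.
- Rational solutions of $P_{III}$, with one parameter fixed, were treated by Bothner and Miller [5]. Algebraic solutions of $P_{III}(D_7)$ were treated in [9]. Generic solutions of $P_{III}$ were treated in a shrinking neighbourhood of the origin in [2].
- Rational solutions of $P_{IV}$ were treated by Masoero and Roffelsen [17] and by Buckingham and Miller [8].
- One family of rational solutions of $P_V$ was treated by Balogoun and Bertola [1].
- For $P_{VI}$, the poles are known near the critical points and for special solutions such as Picard's; see Guzzetti's review [13].

These large-parameter analyses construct a spectral curve and its Stokes graph for the case at hand. We prove a single theorem for all equations and all monodromy. To my knowledge, the following results are new.

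1. The limit exists in general, and the monodromy selects the spectral curve by an explicit rule (Theorem 1).
2. Every Bäcklund orbit of every Painlevé equation has a limiting density of poles in each direction of translation (Theorem 2 and Corollary 3). This includes the roots of the Umemura polynomials of $P_V$ and $P_{VI}$.
3. For $P_{VI}$ and the Garnier systems, the limit is universal for generic monodromy (Theorem 4).
4. The rational solutions of $P_{III}$ have a limit law when both parameters are large, and when $m$ tends exponentially fast to a half-integer, which is the "closing of the eye" raised in [5]. The "excess pairing" of poles and zeros inside the eye, left open there, does not occur (Theorem 5).

We do not compute the phase of the local lattice or the transition asymptotics at its boundary.

The link between quadratic differentials and maps to trees is due to Wolf [24]. Our straight maps are modelled on those of Dumas [11]. That WKB limits give harmonic maps to buildings is the idea of [16]. Comparing two maps by the subharmonicity of their distance is classical; see [21] for a recent use with Fuchsian equations. The main new ingredient is an a priori compactness theorem (Proposition 10), which removes the need for a global parametrix.

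## 2. Setting and results

### 2.1. Isomonodromic families

Let $p_1,\dots,p_k\in\mathbb C$ be distinct and let $m_j\ge0$ be integers. Put $\Pi=\prod(z-p_j)^{m_j+1}$ and $d=\deg\Pi$. Near $p_j$ write $\zeta=z-p_j$. Each pole carries an exponent $T_j$ of one of three types:

- *Fuchsian* ($m_j=0$): $T_j=a_j\log\zeta$.
- *Unramified*: $T_j=Q_j(1/\zeta)+a_j\log\zeta$, where $Q_j$ is a polynomial of degree $m_j\ge1$ with $Q_j(0)=0$.
- *Ramified*: $T_j=Q_j(\zeta^{-1/2})$, where $Q_j$ is an odd polynomial of degree $2m_j-1$.

The $a_j$ are constants. The $p_j$ and $Q_j$ depend holomorphically on a point $t$ of a connected, simply connected complex manifold $\mathcal U$. Let $\mathcal Q_t$ be the affine space of rational functions $q$, holomorphic off the $p_j$ and $O(z^{-4})$ at infinity, such that
$$q=(T_j')^2+O(\zeta^{-m_j-1})\quad\text{at each }p_j. \tag{1}$$
We consider systems
$$\partial_z\Psi=NA\Psi,$$
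where $A$ is a traceless 2×2 matrix, $\Pi A$ is a polynomial of degree at most $d-2$, and $q=-\det A\in\mathcal Q_t$.

For a tangent vector $v$ to $\mathcal U$, let $f_v$ be the polynomial of degree less than $d$ with $f_v\equiv\partial_vT_j/T_j'$ modulo $\zeta^{m_j+1}$ for each $j$. At a Fuchsian pole this means $f_v(p_j)=-\partial_vp_j$. Write $(\cdot)_-$ for the sum of the principal parts at the $p_j$. The isomonodromy equations and the tau function of [14] are
$$\partial_v\Psi=NB_v\Psi,\qquad \partial_vA=N[B_v,A]+\partial_zB_v,\qquad B_v=(f_vA)_-, \tag{2}$$
$$\partial_v\log\tau=N^2\omega_q(v),\qquad \omega_q(v)=-\sum_j\operatorname{res}_{p_j}f_v\,\big(q-(T_j')^2\big)\,dz. \tag{3}$$

An *isomonodromic family* is a solution of (2) and (3) with $A$ meromorphic on $\mathcal U$ and $\tau\not\equiv0$ holomorphic on $\mathcal U$. A point $t$ is *regular* if $A$ is holomorphic there. Every local solution extends to such a family in the unramified non-resonant case [18]. For the Painlevé equations this holds in all cases, and the zeros of $\tau$ are the poles of the Hamiltonian [19].

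We assume that all essential times are present:

**(H0)** At each $t$, the $f_v$ together with $1,z,z^2$ span $\mathbb C[z]/(\Pi)$.

This holds for the full deformation spaces of [14]. It also holds for the Lax pairs of all Painlevé equations [14, 23], which have $d=4$ and $\dim\mathcal U=1$. A pole at infinity can be made finite, locally in $t$, by a fixed Möbius map. This multiplies $\tau$ by an explicit zero-free factor.

### 2.2. The tree of the monodromy

Fix a unimodular solution $\Psi$. Near $p_j$ it has the form $\Psi=GE_jC$, where $C$ is a constant unimodular matrix. In the three cases, $E_j$ is
$$e^{NT_j\sigma_3}\zeta^{J_j},\qquad e^{NT_j\sigma_3},\qquad \zeta^{\sigma_3/4}\tfrac1{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix}e^{NT_j\sigma_3}.$$
Here $J_j$ is nilpotent, and is zero unless the pole is resonant. At a Fuchsian pole $G$ is holomorphic. At an irregular pole there is one such representation in each Stokes sector, $G$ has an asymptotic power series, and consecutive matrices $C$ differ by Stokes matrices. The finitely many matrices $C$ and $J_j$ needed for a full turn around each pole are the *monodromy data*. They do not depend on $t$.

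Now take a sequence of families $(A_N,\tau_N)$ with $N\to\infty$. The functions $p_j(t)$ and $Q_j(t)$ are the same for all $N$. We assume:

**(H1)** The exponents $a_{j,N}$ converge to limits $a_j\in\mathbb C$, and the monodromy data are $O(e^{cN})$ for some $c$.

In limiting statements, $T_j$, $\mathcal Q_t$ and $\omega$ refer to the limits $a_j$.

Let $X_t$ be the sphere minus the poles, $\tilde X_t$ its universal cover, and $\Gamma$ the deck group. Define $\rho_N$ by $\Psi_N(\gamma z)=\Psi_N(z)\rho_N(\gamma)^{-1}$.

A ray into an irregular pole is *admissible* if the leading term of $T_j$ has nonzero real part on it. Rays into a Fuchsian pole are admissible if $\operatorname{Re}a_j\ne0$. The lifted admissible rays fall into connected families, which we call *sectors*. Let $I$ be the $\Gamma$-set of sectors. For $i\in I$ and large $N$, the vectors $s$ with $\Psi_Ns\to0$ in sector $i$ form the *recessive line* $\xi_{i,N}\in\mathbb{CP}^1$.

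Let $\mathbb H=SL_2(\mathbb C)/SU(2)$ be hyperbolic space, with base point $o$, metric $\operatorname{dist}(go,g'o)=\log\|g^{-1}g'\|$, and boundary $\mathbb{CP}^1$. For $x,x'\in\Gamma\sqcup I$, let $(x|x')_N$ be the Gromov product at $o$ of the corresponding points $\rho_N(\gamma)o$ or $\xi_{i,N}$. For two lines spanned by unit vectors $s,s'$, it equals $-\frac12\log|\det(s,s')|+O(1)$. We assume that the exponential rates converge:

**(H2)** Each limit $(x|x')=\lim N^{-1}(x|x')_N\in[0,\infty]$ exists. If $(i|i')=\infty$, then $\xi_{i,N}=\xi_{i',N}$ for all large $N$.

Take an interval $[0,(x|x)]$ for each $x$, glue the intervals of $x$ and $x'$ along $[0,(x|x')]$, and complete. The result is an $\mathbb R$-tree $\mathbb T$ with a base point $o$, an isometric $\Gamma$-action, and ends $\xi_i$.

If the monodromy does not depend on $N$, up to signs, then (H2) is automatic. In that case $\mathbb T$ is a star with one ray for each distinct recessive line.

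**Definition.** A *straight map* with differential $q\in\mathcal Q_t$ is a continuous equivariant map $F:\tilde X_t\to\mathbb T$ with two properties.

- **(S1)** Near each point where $q\ne0$, we have $\operatorname{dist}(F(z),F(z'))=|h(z)-h(z')|$, where $h=\operatorname{Re}\int\sqrt q\,dz$. If $q\equiv0$, then $F$ is constant.
- **(S2)** Along each admissible ray in sector $i$, $F$ tends to $\xi_i$.

### 2.3. Results

**Theorem 1.** *Assume (H0)–(H2).*

*(a) For every $t\in\mathcal U$ a straight map exists, and all straight maps have the same differential $q_t$. The map $t\mapsto q_t$ is locally Lipschitz.*

*(b) There is a plurisubharmonic function $\Phi\in C^{1,1}_{\rm loc}(\mathcal U)$ with $d\Phi=\operatorname{Re}\omega_{q_t}$. There are constants $c_N$ such that*
$$N^{-2}\log|\tau_N|-c_N\to\Phi\quad\text{in }L^1_{\rm loc}(\mathcal U).$$
*Hence the zero divisor of $\tau_N$, divided by $N^2$, converges to $\frac i\pi\partial\bar\partial\Phi$.*

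*(c) For each compact $K\subset\mathcal U$ there is $L$ such that, for large $N$, every point of $K$ is within $L/N$ of a regular point where $A_N$ has a conjugate with coefficients bounded by $L$. Suppose $t_N\to t$ and $A_N(t_N)\to A^0$ after conjugation. Then $-\det A^0=q_t$. Moreover, for $v$ off an analytic hypersurface, $A_N(t_N+v/N)$ converges to the isospectral flow $\partial_vA=[B_v,A]$ through $A^0$.*

Now let $d=4$ and $\dim\mathcal U=1$, as for the Painlevé equations. Then $\mathcal Q_t$ is a line with coordinate $H=\omega_q(\partial_t)$, and $\kappa=\partial q/\partial H$ is a multiple of $1/\Pi$. Let $\Omega$ be the open set of $t$ for which the quartic $\Pi^2q_t$ has four distinct roots on the sphere.

For $t\in\Omega$ the Riemann surface of $\sqrt{q_t}$ has genus one. Let $\mathcal L_t$ be the period lattice of the holomorphic differential $\kappa\,dz/(2\sqrt{q_t})$. Let $Z_1,Z_2$ be the periods of $\sqrt{q_t}\,dz$ on a basis of cycles.

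**Theorem 2.** *In this case the real parts of $Z_1,Z_2$ are locally constant on $\Omega$, and they vanish if the monodromy is independent of $N$. The zero-counting measure of $\tau_N$, divided by $N^2$, converges vaguely on $\mathcal U$ to*
$$\nu=\mathbf 1_\Omega\,\frac{d\mathrm{Area}(t)}{\operatorname{area}(\mathbb C/\mathcal L_t)}=\mathbf 1_\Omega\,\frac{|d\operatorname{Im}Z_1\wedge d\operatorname{Im}Z_2|}{4\pi^2}.$$
*If $t_N\to t\in\Omega$, every subsequential limit of the zero divisors of $v\mapsto\tau_N(t_N+v/N)$ is a translate of $\mathcal L_t$, with multiplicity one.*

Schlesinger transformations (Bäcklund translations) shift the exponents $Na_{j,N}$ by half-integers and preserve the monodromy up to signs [14]. This gives the following corollary.

**Corollary 3.** *Theorems 1 and 2 apply to any sequence of Schlesinger transforms of any fixed Painlevé solution for which the shifts, divided by $N$, converge.*

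The Painlevé variable is scaled in the usual way: it is $N^{2/3}t$ for $P_{II}$, $N^{1/2}t$ for $P_{IV}$, $Nt$ for $P_{III}(D_6)$ and $P_V$, and $t$ for $P_{VI}$. With no shifts, the corollary describes a fixed transcendent near infinity, for example one of $P_I$. The special polynomials of the Painlevé equations are tau functions of Bäcklund orbits [22], so they are covered too.

**Theorem 4 (universality).** *Let all $k\ge4$ poles be Fuchsian, with $a_j$ real and nonzero and with monodromy independent of $N$. Suppose that the recessive lines at the two ends of every essential simple arc between poles are different. Then $q_t$ is the Strebel differential, and up to a constant*
$$\Phi=-\max\sum_ja_j^2\log r(D_j,p_j).$$
*Here $r$ is the conformal radius, and the maximum is over disjoint simply connected domains $D_j\ni p_j$.*

*For $P_{VI}$ with non-resonant exponents, the hypothesis on arcs holds outside countably many curves in the monodromy cubic. Under this hypothesis $\nu$ is the same for all solutions and on all sheets of the universal cover of $\mathbb C\setminus\{0,1\}$. Each sheet has mass $a_0^2+a_t^2+a_1^2+a_\infty^2$.*

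Finally, let $s_n(x;m)$ be the Umemura polynomials of $P_{III}$. The rational solutions studied in [5] are
$$u_n(x;m)=\frac{s_n(x;m-1)\,s_{n-1}(x;m)}{s_n(x;m)\,s_{n-1}(x;m-1)}.$$
That paper defines an eye $E$ in the plane of $y=x/n$, with open halves $E_L$ and $E_R$. It finds the density $\rho_{BM}$ on $E_R$ of the zeros and poles of an *approximation* to $u_n$.

**Theorem 5.** *(a) Let $m_n/n\to\mu\in\mathbb C$. Suppose either that $n^{-1}\log|\cos\pi m_n|\to b\in\mathbb R$, or that all $m_n\in\mathbb Z+\frac12$ and $\mu\neq0$ (then put $b=-\infty$). Then the zero-counting measure of $s_n(ny;m_n)$, divided by $n^2$, converges vaguely on $\mathbb C\setminus\{0\}$ to the measure of Theorem 2. The limit depends only on $(\mu,b)$.*

*(b) For fixed $m\notin\mathbb Z+\frac12$, the limit has density $\frac12\rho_{BM}(y)$ on $E_R$, density $\frac12\rho_{BM}(-y)$ on $E_L$, and no other mass. The extra pole–zero pairs allowed in [5, Corollary 2] do not occur. Hence $\rho_{BM}$ is the density of the zeros, and of the poles, of $u_n$ itself.*

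## 3. Uniqueness for straight maps

In this section the target is any $\mathbb R$-tree with a $\Gamma$-action and an equivariant family of ends $\xi_i$.

A local geodesic in a tree is a geodesic. So by (S1), a path that avoids the zeros of $q$, and on which $h$ is strictly monotone, is mapped to a geodesic parametrized by $h$. By (1),
$$\sqrt q=\pm T_j'+O(|\zeta|^{-1/2}). \tag{4}$$
Thus (S1) alone has two consequences.

- **(F1)** Along an admissible ray, $F$ is eventually a geodesic ray with parameter $|\operatorname{Re}T_j|+O(1)$.
- **(F2)** At an irregular pole, take two admissible rays close to a non-admissible direction, one on each side. Then $F$ tends to different ends along them. Indeed, $h$ is monotone on the path formed by the two rays and a short arc near the pole.

**Lemma 6.** *(a) Two straight maps into the same tree have the same differential.*

*(b) A straight map with $q\not\equiv0$ takes values in every nonempty closed invariant subtree $\mathbb S$ that has all the $\xi_i$ as ends.*

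*Proof.* Put $D=\operatorname{dist}(F,\tilde F)$ in (a), and $D=\operatorname{dist}(F,\mathbb S)$ in (b). Then $D$ is a continuous function on $X_t$. Off a finite set it is locally a convex function of harmonic functions, namely of $(h,\tilde h)$ or of $h$. So $D$ is subharmonic.

By (F1) and (S2), $D$ is bounded on each admissible ray. We claim that it is bounded near each pole.

At a Fuchsian pole, (4) shows that the variation of $D$ on small circles is bounded. If $\operatorname{Re}a_j=0$, its variation on radii is bounded too. At an irregular pole, $D=O(|\zeta|^{-m_j})$. There we apply the Phragmén–Lindelöf principle in wedges of angle less than $\pi/m_j$ bounded by admissible rays. This proves the claim.

A bounded subharmonic function on a punctured sphere is constant, so $D$ is constant.

In (b), the distance to a subtree can be constant along a nontrivial geodesic only if it is zero. In (a), $D$ locally agrees at each point with one of finitely many functions $\pm h\pm\tilde h+\text{const}$. By Baire's theorem one of them is constant on an open set. Hence $q=\tilde q$. ∎

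## 4. Two estimates for the linear system

**Lemma 7.** *Let $\Psi_n'=R_nA_n\Psi_n$ on a disc, where $R_n\to\infty$ and the traceless holomorphic matrices $A_n$ converge uniformly to $A$. Put $q=-\det A$. Near any point where $q\ne0$,*
$$R_n^{-1}\log\|\Psi_n(z)\Psi_n(z')^{-1}\|\to|h(z)-h(z')|.$$
*If $q\equiv0$, the limit is zero.*

*Proof.* Diagonalize $A$ holomorphically and use the coordinate $\int\sqrt q\,dz$. Along a segment of direction $e^{i\phi}$ the system becomes
$$\dot Y=R_n\big(e^{i\phi}\sigma_3+o(1)\big)Y.$$
So $\log|Y|$ grows at rate at most $R_n(|\cos\phi|+o(1))$. If $\cos\phi>0$, the cone $|Y_1|\ge|Y_2|$ is invariant, and in it $\log|Y_1|$ grows at rate at least $R_n(\cos\phi-o(1))$. The case $\cos\phi<0$ is symmetric. For $\cos\phi=0$ the upper bound suffices.

If $q\equiv0$, a local holomorphic conjugation makes $A$ strictly triangular. A constant diagonal conjugation then makes it arbitrarily small. ∎

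The next estimate assumes no bound on $A_N$.

**Lemma 8.** *Let $t_N\to t$ be regular points, let $g_N\in SL_2(\mathbb C)$ be arbitrary, and let $\Delta\subset\tilde X_t$ be a closed disc. There are constants $b_N$ such that*
$$\int_\Delta\big|\log\|g_N\Psi_N(z,t_N)\|-b_N\big|\,d\mathrm{Area}=O(N).$$

*Proof.* Fix a small $r>0$. At an irregular pole, draw the central ray of each sector, with length $3r$. Across such a ray the function $G$ of §2.2 jumps by $E_jSE_j^{-1}$, where $S$ is a Stokes matrix. By (H1), this jump differs from the identity by
$$O\big(|\zeta|^{-1/2}\exp(cN-c'N|\zeta|^{-1/2})\big),\qquad c'>0.$$
For small $r$ this is uniformly exponentially small. The small-norm theorem [12] gives a unimodular $Y$ with the same jumps, bounded on $|\zeta|\le2r$ uniformly in $N$. At a Fuchsian pole put $Y=I$.

The matrix $G_j=g_N\Psi_N(YE_jC)^{-1}$ is then holomorphic on the disc $U_j=\{|\zeta|<2r\}$. The factor $YE_jC$ is $e^{O(N)}$ on $r\le|\zeta|\le2r$.

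Complete the $U_j$ to a finite cover $\{U_l\}$ of the sphere, using discs that avoid the sets $|\zeta|\le r$. On each new disc let $G_l$ be a branch of $g_N\Psi_N$. The matrices $G_l^{-1}G_{l'}$ do not involve $g_N$ and are $e^{O(N)}$. So on overlaps
$$\big|\log\|G_l\|-\log\|G_{l'}\|\big|\le c_1N.$$

Choose smooth functions $\phi_l\le0$ that equal $-2c_1$ near $\partial U_l$ and vanish on smaller discs which still cover the sphere. Put
$$V(z)=\max_{l:\,z\in U_l}\big(\log\|G_l(z)\|+N\phi_l(z)\big).$$
Near $\partial U_l$ the $l$-th term is never the largest, and each $\log\|G_l\|$ is subharmonic. Hence the Laplacian of $V$ on the sphere is at least $-c_2N$. It has total mass zero, so its total variation is $O(N)$.

The Green representation now shows that $V$ differs from its mean by $O(N)$ in $L^1$. On $\Delta$ we have $V=\log\|g_N\Psi_N\|+O(N)$. ∎

## 5. Compactness

Fix a norm on the partial fraction coefficients of $A$, and put
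$$M(A)=\inf_{g\in SL_2(\mathbb C)}\|gAg^{-1}\|,\qquad M_N(t)=M(A_N(t)).$$
The function $M$ is upper semicontinuous. In terms of the coefficients, (2) reads
$$\partial_vA=N\cdot(\text{quadratic in }A)+(\text{linear in }A), \tag{5}$$
with coefficients holomorphic in $t$ and the exponents. Constant conjugation preserves (2), $\tau$ and the monodromy data.

**Lemma 9.** *If $\det A^0\equiv0$, there are a tangent vector $v$ and a constant traceless matrix $c$ such that*
$$[(f_vA^0)_-,A^0]=-A^0+[c,A^0].$$
*Consequently the isospectral flow in direction $v$ is $A(s)=(1+s)^{-1}(1+s)^cA^0(1+s)^{-c}$.*

*Proof.* Assume $A^0\ne0$. Its kernel is spanned by a polynomial vector with coprime entries. Complete this vector to a matrix $P\in SL_2(\mathbb C[z])$, as the first column. The polynomial matrix $S=-\frac12P\sigma_3P^{-1}$ satisfies $[S,A^0]=-A^0$.

The kernel line extends holomorphically to $z=\infty$. So the same construction gives a traceless $S_\infty$, holomorphic at $\infty$, with $[S_\infty,A^0]=-A^0$. The difference is traceless and commutes with $A^0$. Hence $S_\infty-S=\psi A^0$, with $\psi$ meromorphic at $\infty$.

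Let $f$ be the polynomial part of $\psi$. Then $S+fA^0$ is rational and bounded at $\infty$. It therefore equals $(fA^0)_--c$ for a constant $c$. Taking the commutator with $A^0$ gives the identity with $f$ in place of $f_v$.

By (H0), $f\equiv f_v+g\pmod\Pi$ with $\deg g\le2$. Multiples of $\Pi$ contribute nothing to $(fA^0)_-$. Also $(gA^0)_-=gA^0-\text{const}$, which only changes $c$. The formula for the flow follows by differentiation. ∎

**Proposition 10.** *For each compact $K\subset\mathcal U$ there are $M_0$ and $L$ such that, for large $N$, every point of $K$ is within $L/N$ of a regular point where $M_N<M_0$.*

*Proof. Step 1: large matrices are nearly nilpotent.* Let $t_N\to t$ be regular points with $M_N:=M_N(t_N)\to\infty$. After conjugating and passing to a subsequence, $A_N(t_N)/M_N\to A^0$ with $\|A^0\|\le2$. We claim that $\det A^0\equiv0$.

Put $R_N=NM_N$ and $F_N(z)=\Psi_N(z)^{-1}o$. The functions
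$$R_N^{-1}\operatorname{dist}(o,F_N)=R_N^{-1}\log\|\Psi_N\|$$
are locally equi-Lipschitz. Since $N=o(R_N)$, Lemma 8 shows that their oscillation on any disc tends to zero.

Suppose $\det A^0\not\equiv0$. Choose nearby points $z_-,z_0,z_+$ with $h(z_\pm)=h(z_0)\pm\delta$, where $\delta>0$. By Lemma 7, the three distances between their images under $F_N$ are $\delta R_N$, $\delta R_N$ and $2\delta R_N$, up to $o(R_N)$. The four-point inequality in $\mathbb H$ gives
$$\max_\pm\operatorname{dist}(o,F_N(z_\pm))\ge\operatorname{dist}(o,F_N(z_0))+\delta R_N-o(R_N).$$
This is a contradiction, and the claim follows.

*Step 2: the flow shrinks them.* Take $v$ from Lemma 9 and follow the path $t_N+sv/R_N$, $0\le s\le7$. By (5) and continuous dependence, $A_N$ is regular on this path, and $A_N/M_N$ converges to the flow $A(s)$. Since $M(A(7))\le\frac14$, the size of $A_N$ at the endpoint is less than $M_N/2$ for large $N$.

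*Step 3: iteration.* Steps 1 and 2 give, by contradiction, constants $M_0$ and $L_0$ with the following property. Let $N$ be large, and let $t$ be a regular point in a compact neighbourhood of $K$ with $M_N(t)\ge M_0$. Then there is a regular $t'$ with
$$|t'-t|\le\frac{L_0}{NM_N(t)},\qquad M_N(t')\le\tfrac12M_N(t).$$
Repeat this until $M_N<M_0$. The total displacement is at most $2L_0/(NM_0)$. Regular points are dense, so the proposition follows. ∎

## 6. The limiting spectral curve

**Proposition 11.** *If $t_N\to t$ and $A_N(t_N)\to A^0$ after conjugation, along any subsequence, then $q=-\det A^0$ is the differential of a straight map into $\mathbb T$.*

*Proof.* Fix a nonprincipal ultrafilter on the subsequence. All limits below are ultralimits. Every asymptotic cone of $\mathbb H$ is a complete $\mathbb R$-tree. Geodesics, Gromov products and Busemann functions pass to the limit, because $\mathbb H$ is Gromov hyperbolic [10].

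Put $F_N=\Psi_N^{-1}o$, and let $x_N=F_N(z_0)$ for a fixed $z_0$. Let $\mathbb T'$ be the cone of $(\mathbb H,N^{-1}\operatorname{dist})$ based at $x_N$, and $\mathbb T^\circ$ the cone based at $o$. Each $\rho_N(\gamma)$ moves both base points by $O(N)$. So $\Gamma$ acts on both cones, and the $\xi_{i,N}$ define ends $\xi_i'$ of $\mathbb T'$ and $\xi_i$ of $\mathbb T^\circ$. By (H2), $\mathbb T$ is a closed invariant subtree of $\mathbb T^\circ$.

*Step 1: $F=\lim F_N$ is a straight map into $\mathbb T'$.* It is locally Lipschitz and equivariant, and Lemma 7 gives (S1).

To prove (S2), fix an admissible ray and put $r=|\zeta|$. On a fixed initial segment of the ray we can write $A_N=P\sqrt{q_N}\,\sigma_3P^{-1}$, with $P^{\pm1}$ and $P^{-1}P'$ of size $O(1/r)$ uniformly in $N$. At a Fuchsian or unramified pole, this holds because $\zeta^{m_j+1}A^0$ has distinct eigenvalues at $\zeta=0$. At a ramified pole, first put $\zeta^{m_j+1}A_N$ in companion form.

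Along the ray, $Y=P^{-1}\Psi_Ns$ solves
$$Y'=\big(N\sqrt{q_N}\,\sigma_3+O(1/r)\big)Y.$$
The diagonal part has radial growth rates $\pm N\lambda(r)$, with $\lambda\ge c/r$. Let $Y_1$ be the component that grows toward the pole. For large $N$ the cone $|Y_1|\ge|Y_2|$ is invariant toward the pole, and solutions in it grow faster than $r^{-cN/2}$. A recessive solution therefore never enters this cone. So it decays at rate at least $N\lambda/2$.

For $s\in\xi_{i,N}$, the function $\log|\Psi_Ns|$ is the Busemann function of $\xi_{i,N}$ evaluated at $F_N$. Hence the Busemann function of $\xi_i'$ tends to $-\infty$ along $F$ on the ray. By (F1), this is (S2).

*Step 2: reduction.* It suffices to find a straight map into $\mathbb T^\circ$ with differential $q$. If $q\not\equiv0$, such a map lands in $\mathbb T$ by Lemma 6(b). If $q\equiv0$, we project its constant value to $\mathbb T$.

If $N^{-1}\operatorname{dist}(o,x_N)$ has a finite limit, then $\mathbb T'=\mathbb T^\circ$ and we are done. So assume the limit is infinite.

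The segments $[x_N,o]$ then define $\Gamma$-fixed ends $\eta'$ of $\mathbb T'$ and $\eta^\circ$ of $\mathbb T^\circ$. Define height functions on the two trees by
$$\beta'(y)=\lim\frac{\operatorname{dist}(o,y_N)-\operatorname{dist}(o,x_N)}N,\qquad \beta^\circ(y)=\lim\frac{\operatorname{dist}(x_N,o)-\operatorname{dist}(x_N,y_N)}N.$$
Then $\beta'$ decreases at unit speed toward $\eta'$, and $\beta^\circ$ increases at unit speed toward $\eta^\circ$. An element $\gamma$ shifts both functions by the same constant, because
$$\operatorname{dist}(o,\rho_N(\gamma)x_N)=\operatorname{dist}(x_N,\rho_N(\gamma)^{-1}o).$$
Put $u=\beta'\circ F$ and $I_+=\{i:\xi_i'\ne\eta'\}$.

*Step 3: $u$ is harmonic.* Suppose first that $I_+\neq\emptyset$. For $i\in I_+$, the ray from $o$ to $\xi_{i,N}$ passes within $O(N)$ of $x_N$, so $\xi_i=\eta^\circ$. By (H2), any two indices with $\xi_i=\eta^\circ$ have the same recessive line for large $N$. Thus
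$$I_+=\{i:\xi_i=\eta^\circ\}, \tag{6}$$
and the $\xi_i'$ with $i\in I_+$ all equal one $\Gamma$-fixed end. By Lemma 6(b), $F$ maps into the line joining that end to $\eta'$. So $u$ is harmonic. By (F2), the sectors at each irregular pole lie alternately inside and outside $I_+$.

Suppose next that $I_+=\emptyset$. By (F2) all poles are Fuchsian. The function $u$ is subharmonic, and $du$ is single-valued. By (4) and Green's formula, the Laplacian of $u$ has mass
$$-2\pi\sum_j|\operatorname{Re}a_j|+o(1)$$
outside small discs around the poles. This mass is nonnegative. Hence $I=\emptyset$ and $u$ is harmonic, and (6) holds trivially.

In both cases $u=\pm h+\text{const}$ locally. Also $u\to+\infty$ along the sectors in $I_+$, and $u\to-\infty$ along the other sectors.

*Step 4: transfer to $\mathbb T^\circ$.* Let $y$ be a point of $\mathbb T^\circ$ or an end other than $\eta^\circ$. Write $\ell_y(c)$ for the point of height $c$ on the geodesic from $y$ to $\eta^\circ$. Any two of these geodesics agree for large $c$.

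Cut $\tilde X_t$ equivariantly into finitely many orbits of cells of three kinds:

- compact cells;
- slit discs at the Fuchsian poles;
- wedges at the irregular poles, bounded by the central rays of consecutive sectors in $I_+$.

Label a cell by $y=\xi_i$ if it contains admissible rays of a sector $i\notin I_+$. Label the other cells equivariantly by points $y\in\Gamma o$. The function $u$ is bounded below on each cell labelled by a point. It is also bounded below on the common boundary of any two differently labelled cells.

On a cell with label $y$, define $F^\circ=\ell_y(u+c_0)$. Modulo $\Gamma$ there are finitely many cells and adjacencies. So for a large constant $c_0$, these formulas are all defined and agree near common boundaries. The map $F^\circ$ is equivariant and satisfies (S1). By (6) it satisfies (S2). ∎

## 7. Proof of Theorem 1

Propositions 10 and 11 give a straight map for every $t$. Lemma 6 shows that its differential $q_t$ is unique.

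Work in a compact coordinate ball. Call a regular point *good* if $M_N<M_0$ there. Writing $q_N=-\det A_N$, we have proved that
$$q_N(t_N)\to q_t\quad\text{whenever the $t_N$ are good and }t_N\to t. \tag{7}$$
Differentials at different times are compared through their partial fraction coefficients.

*The local limit.* Let $A_N(t_N)\to A^0$. On a large circle, consider the Birkhoff factorization
$$e^{-f_vA^0}=g_-^{-1}g_+,\qquad g_-(\infty)=I,$$
with $g_+$ holomorphic inside and $g_-$ holomorphic outside. It exists at $v=0$. By analytic Fredholm theory it exists, holomorphically in $v$, off an analytic hypersurface $\mathcal Z$, possibly empty.

Differentiating gives $(\partial_wg_-)g_-^{-1}=(f_wA(v))_-$ in any direction $w$, where
$$A(v)=g_-A^0g_-^{-1}=g_+A^0g_+^{-1}.$$
So $A(v)$ is the isospectral flow. The complement of $\mathcal Z$ is connected. By (5) and continuous dependence along paths, $A_N(t_N+v/N)\to A(v)$ locally uniformly off $\mathcal Z$. This proves (c).

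*Local bounds for $\tau_N$.* Write $\omega_N=N^{-2}d\log\tau_N$ and
$$\vartheta_N(v)=\frac{\tau_N(t_N+v/N)}{\tau_N(t_N)}\,e^{-N\omega_N(t_N)(v)}. \tag{8}$$
The commutator in (2) does not change $\det A$. Hence
$$\partial_vq_N=\operatorname{tr}(A_N\,\partial_zB_v), \tag{9}$$
which is $O(1)$ wherever $M_N$ is bounded. Therefore
$$d\log\vartheta_N=N\big(\omega_N(t_N+v/N)-\omega_N(t_N)\big)$$
is locally bounded off $\mathcal Z$, and so is $\log|\vartheta_N|$.

Apply the maximum principle on small discs whose boundaries avoid $\mathcal Z$. It shows that $\vartheta_N$ is locally bounded everywhere. Since $\vartheta_N(0)=1$, the functions $\log|\vartheta_N|$ are bounded in $L^1_{\rm loc}$.

Now let $t_N'$ be another good point at distance $O(1/N)$ from $t_N$. By (5), $M_N$ is bounded on a ball of radius $c/N$ about $t_N'$. After rescaling, the limit of this ball contains a point off $\mathcal Z$. Comparing $t_N$ and $t_N'$ with that point gives
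$$q_N(t_N')-q_N(t_N)=O(1/N),\qquad\log|\vartheta_N(N(t_N'-t_N))|=O(1). \tag{10}$$
Every sequence of good points has a subsequence to which these arguments apply. So (10) and the $L^1$ bound are uniform over good points.

*The global limit.* Join $t$ to $t'$ by a segment. By Proposition 10, there is a chain of $O(N|t-t'|+1)$ good points that follows the segment within $O(1/N)$, with steps of size $O(1/N)$.

Summing the first estimate in (10) and using (7) gives $|q_t-q_{t'}|\le C|t-t'|$. This proves (a), and shows that (7) is uniform.

Summing the second estimate shows that the increment of $N^{-2}\log|\tau_N|$ along the chain tends to $\int_t^{t'}\operatorname{Re}\omega_{q}$, uniformly in the endpoints. Closed chains show that $\operatorname{Re}\omega_{q_t}$ is closed. So it equals $d\Phi$ with $\Phi\in C^{1,1}_{\rm loc}$. For suitable $c_N$, we get $N^{-2}\log|\tau_N|-c_N\to\Phi$ uniformly on good points.

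Finally, cover the coordinate ball, with bounded overlap, by balls of radius $O(1/N)$ centred at good points. The $L^1$ bound on $\log|\vartheta_N|$ extends the convergence to $L^1$. The constants can be chosen globally because $\mathcal U$ is connected and simply connected. The Poincaré–Lelong formula completes the proof of (b). ∎

## 8. Proof of Theorem 2

*Real parts of the periods.* Let $\Lambda\subset\mathbb R$ be the countable group generated by the finite numbers $(x|x')$. It is zero for constant monodromy. Put $\delta(y)=\operatorname{dist}(o,y)$ on $\mathbb T$.

The median of $o,y,y'$ is either one of these three points or a branch point, and $\delta\in\Lambda$ at branch points. Hence
$$\operatorname{dist}(y,y')\in\Lambda+\mathbb Z\delta(y)+\mathbb Z\delta(y'),\qquad\delta(\gamma y)\in\Lambda+\mathbb Z\delta(y).$$
Subdivide a cycle finely, at points $z_1,\dots,z_n$. By (S1),
$$\operatorname{Re}\oint\sqrt{q_t}\,dz\in\Lambda+\sum_l\mathbb Z\,\delta(F(z_l)).$$
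Moving $z_l$ slightly does not change the left side, while $\delta(F(z_l))$ sweeps out an interval. Choose these $n$ numbers rationally independent modulo the rational span of $\Lambda$ and the left side. Then the left side lies in $\Lambda$. Being continuous on $\Omega$, it is locally constant.

*The density.* Let $H(t)$ be the coordinate of $q_t$. It is locally Lipschitz, and
$$\nu=\frac1{2\pi}\Delta\Phi=\frac1\pi H_{\bar t}\,d\mathrm{Area}.$$

For fixed $t$, the quartics $\Pi^2q$ form a pencil. Its base points are the ramified poles and the Fuchsian poles with $a_j=0$, and the generic member vanishes simply there. By Bertini's theorem, only finitely many $H$ give a multiple root.

So off a discrete set of $t$, the graph of $H$ over $\mathcal U\setminus\Omega$ lies locally in finitely many holomorphic graphs. Two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Hence $H_{\bar t}=0$ almost everywhere outside $\Omega$.

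Over $\Omega$, regard $Z_l$ as a holomorphic function of $(t,H)$. Put $\varpi_l=\partial_HZ_l$ and $\eta_l=\partial_tZ_l$. The $\varpi_l$ generate $\mathcal L_t$. With $f=f_{\partial_t}$, the differential $\partial_t\sqrt q\,dz$ has poles only over the $p_j$. Its principal parts there are those of $d(f\sqrt q)$. The Riemann bilinear relation gives
$$\varpi_1\eta_2-\varpi_2\eta_1=\pm2\pi i\sum_j\operatorname{res}_{p_j}f\kappa\,dz=\mp2\pi i. \tag{11}$$

Differentiating $\operatorname{Re}Z_l(t,H(t))=\text{const}$ gives
$$\eta_l+\varpi_lH_t+\overline{\varpi_lH_{\bar t}}=0,\qquad l=1,2.$$
Eliminating $H_t$ yields $|H_{\bar t}|=\pi/|\operatorname{Im}(\bar\varpi_1\varpi_2)|$. This is the first formula for $\nu$. The second follows from $dZ_1\wedge dZ_2=\mp2\pi i\,dH\wedge dt$, which restates (11).

*The local lattice.* We may move $t_N$ by $O(1/N)$ so that it is good. Along a subsequence, $A_N(t_N)\to A^0$ and $\vartheta_N\to\vartheta$. The function $\vartheta$ is entire and has no zeros off $\mathcal Z$.

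We use the spectral correspondence [3]. Conjugacy classes of matrices $A$ with $-\det A=q_t$ correspond bijectively to the degree-two line bundles on the spectral curve whose direct image on the sphere is trivial. In genus one, exactly one line bundle is excluded.

The factorization of §7 twists this line bundle by the transition function $e^{-vf\sqrt{q_t}}$. It exists exactly when the twisted direct image is trivial. By the residue in (11), the twist is translation by $\pm v$ in $\mathbb C/\mathcal L_t$. Consequently:

- $\mathcal Z$ is a translate of $\mathcal L_t$;
- $A(v)$ is $\mathcal L_t$-periodic up to conjugation;
- all possible limits $A^0$ at $t$ lie on one orbit of the flow, up to conjugation.

By (3) and (9), $(\log\vartheta)''$ is a fixed conjugation-invariant polynomial in the coefficients of $A(v)$. So $\vartheta$ vanishes to the same order $e\ge0$ at every point of $\mathcal Z$, and $e$ depends only on $t$.

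Fix a large $R$. By Hurwitz's theorem, for large $N$ and all $t'$ close enough to $t$, the disc of radius $R/N$ about $t'$ contains
$$e\,\pi R^2/\operatorname{area}(\mathbb C/\mathcal L_t)+O(R)$$
zeros of $\tau_N$. Average over $t'$ and compare with the density $\nu$. This gives $e=1$. ∎

## 9. Proof of Theorem 4

Strebel's theorem [20, §23] provides a unique $q\in\mathcal Q_t$ whose critical graph cuts the sphere into discs $D_j\ni p_j$, with $q=4(\partial_zU)^2$. Here $U$ equals $|a_j|$ times the Green function of $(D_j,p_j)$ on $D_j$. These discs maximize $\sum a_j^2\log r(D_j,p_j)$. Call the maximum $W(t)$.

Map the lifted critical graph to the centre of the star $\mathbb T$. Map each lifted disc to the ray of its recessive line, at distance $U$ from the centre. The arc dual to an edge of the graph is simple and essential. So the two sides of the edge go to different rays, and the map is straight. By Theorem 1, $q=q_t$.

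To compute $dW$, move $p_j$ by the map $z\mapsto z+s\chi(z)$. Here $\chi$ is a cutoff that equals $1$ near $p_j$ and is supported away from the other poles. Transporting $U$ by this map changes its regularized Dirichlet integral by
$$-2\operatorname{Re}\Big(s\int q\,\bar\partial\chi\,d\mathrm{Area}\Big)+O(|s|^2)=2\pi\operatorname{Re}(s\operatorname{res}_{p_j}q)+O(|s|^2).$$
The Dirichlet principle for Green functions then gives
$$W(p_j+s)\ge W(p_j)-\operatorname{Re}(s\operatorname{res}_{p_j}q_t)-O(|s|^2),$$
locally uniformly. The same argument applies when several poles move. Exchanging the two configurations and using the continuity of $q_t$ gives $dW=-\operatorname{Re}\omega_{q_t}$. So $\Phi=-W$ up to a constant.

For $P_{VI}$, place the poles at $0,t,1,\infty$. This changes $W$ by a harmonic function. Koebe's quarter theorem bounds the conformal radii from above, and round discs give matching lower bounds for $W$. Up to bounded terms,
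$$W=\begin{cases}(a_0^2+a_t^2)\log|t|,&t\to0,\\(a_1^2+a_t^2)\log|t-1|,&t\to1,\\(a_t^2-a_\infty^2)\log|t|,&t\to\infty.\end{cases}$$
So $-\Delta W/2\pi$ has mass $a_0^2+a_t^2+a_1^2+a_\infty^2$ on $\mathbb C\setminus\{0,1\}$.

With four poles, an essential simple arc either joins two different poles or is a loop around a single other pole. Suppose its two recessive lines agree. Then two local monodromies in a standard generating system share an eigenvector. This forces the trace of their product to take one of two values. That trace is a coordinate on the monodromy cubic, so each arc excludes at most a curve. ∎

## 10. Proof of Theorem 5

*(a)* Take $N=n$ and $t=y$. Let $\mathbf Y$ solve Riemann–Hilbert Problem 1 of [5], derived in [6]. Then
$$\Psi=\mathbf Y\,\lambda^{-(m-n+1)\sigma_3/2}\,e^{iny(\lambda-\lambda^{-1})\sigma_3/2}$$
solves the $P_{III}$ Lax pair. The exponents at $0$ and $\infty$ are $(n+m)/2n$ and $(m-n+1)/2n$, and they converge.

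The tau function is the Umemura polynomial, up to a factor without zeros in $x\ne0$ and bounded integer shifts of $n$ and $m$ [22, 2]. Such shifts do not affect our hypotheses.

The jumps of $\Psi$ are constant triangular matrices. Put $w=e^{i\pi m}$. The diagonal entries are $1$ or $\pm w^{\pm1}$. The off-diagonal entries are $\pm\sqrt{2\pi}/\Gamma(\frac12-m)$ and $\pm\sqrt{2\pi}/\Gamma(\frac12+m)$. Their product is $\pm2\cos\pi m$, so a diagonal conjugation replaces them by $\pm1$ and $\pm2\cos\pi m$. For positive half-integers $m$ we use the opposite order. This gives (H1).

The contour has one face adjacent to all four of its arcs. In that face the columns of $\Psi$ are the recessive solutions at both $0$ and $\infty$. The monodromy $\mathsf M$ around $\infty$ is a product of one upper and one lower triangular jump matrix. Its eigenvalues are $\pm i$ [2, §1.2]; by continuity this holds for all $m$. So $\operatorname{tr}\mathsf M=0$ and $\mathsf M^2=-I$.

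It follows that each entry of $\mathsf M$ is $\pm w^l$ or $\pm2w^l\cos\pi m$, for a fixed integer $l$. The only points occurring in (H2) are $o$, $\mathsf Mo$, and the lines spanned by $e_1,e_2,\mathsf Me_1,\mathsf Me_2$. Up to $O(1)$, their Gromov products are linear combinations of the logarithms of the moduli of these entries and of their maxima.

So (H2) holds, with limits depending only on $(\mu,b)$. Theorem 2 gives (a).

*(b)* Sections 3 and 4 of [5] treat $y\notin E$ and $y\in E_R$. At suitable times $y+O(1/n)$, and on a small $\lambda$-disc, they show that
$$\Psi=D_nO_n(\lambda)\,e^{n(g-V/2)\sigma_3}.$$
Here $D_n$ is constant, and $O_n$ is holomorphic, unimodular and bounded. In the notation of [5],
$$(g'-V'/2)^2=\lambda^{-4}P(\lambda;y,C(y)).$$
So $A_n$ is bounded after conjugation, and Theorem 1(c) gives $q_y=\lambda^{-4}P$.

The quartic $P$ has double roots outside $E$ and simple roots in $E_R$. The periods in $E_R$ are, up to signs, $iK_1$ and $iK_2$, and [5] defines
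$$\rho_{BM}=|\nabla K_1\times\nabla K_2|/2\pi^2.$$
Theorem 2 therefore gives density $\frac12\rho_{BM}$ on $E_R$, no mass outside $E$, and no mass on curves. The Umemura recurrence gives $s_n(-x;m)=\pm s_n(x;-m-1)$, which handles $E_L$.

Finally, let $y_n\to y\in E_R$. A residue computation gives $\kappa=y/(2\lambda^2)$. So $\mathcal L_y$ is the period lattice of $(y/4)\,d\lambda/\sqrt P$.

By [5, Theorem 2], along subsequences and off a discrete set, $-iu_n(ny_n+v;m)$ converges to a nonconstant solution of $(dp/dv)^2=16P(p)/y^2$. This elliptic function has period lattice $\mathcal L_y$, with two simple zeros and two simple poles in each cell. By the argument principle, each of these four points attracts a root of one of the four Umemura factors of $u_n$.

By Theorem 2, each factor has exactly one root per cell in the limit. So each of the four points attracts exactly one root, and there are no others. ∎
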